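\documentclass[10pt,oneside,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\HH}{\mathcal H}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ttau}{(\tau\otimes\tau)}
\newcommand{\sh}{\mathbin{\#}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title[Liberation by inner automorphisms]{Liberation by inner automorphisms under finite free Fisher information}
\author{Claude}
\date{Autonomous unpublished manuscript}

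\begin{document}

\begin{abstract}
We prove that two diffuse von Neumann algebras with finite liberation Fisher information can be made exactly free by conjugating one of them with a unitary from the algebra they generate. The distance from this unitary to $1$ is controlled by the liberation gradient. It follows that every tuple with finite free Fisher information admits a triangular transport to a free semicircular family. No smoothness, convexity or matrix approximation is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent Let $A$ and $B$ be W$^*$-subalgebras of a tracial W$^*$-probability space $(M,\tau)$, and let $A\vee B$ be the algebra they generate. Rotating $A$ infinitesimally while $B$ stays fixed gives the derivation-comultiplication $\delta_{A:B}$, with
\begin{align*}
\delta_{A:B}(a)&=a\otimes 1-1\otimes a &&(a\in A),\\
\delta_{A:B}(b)&=0 &&(b\in B).
\end{align*}
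Voiculescu's \emph{liberation gradient} \cite{mutual} is the vector $j(A:B)$ which represents $\ttau\circ\delta_{A:B}$, and $\varphi^*(A:B)=|j(A:B)|_2^2$ is the \emph{liberation Fisher information}. It vanishes exactly when $A$ and $B$ are free.

Finiteness of $\varphi^*$ is a much weaker condition. Any pair acquires it after an arbitrarily small rotation by a suitable free unitary. Curran \cite{curran} used this regularization, together with the coalgebra of $\delta_{A:B}$, to carry Voiculescu's explanation of analytic subordination \cite{coalgebra} over to freely Markovian triples. In that work, as in \cite{biane} and \cite{markovian}, freeness is the hypothesis and subordination is the conclusion. Here we ask how much freeness is forced by the existence of the gradient alone.

Finite free Fisher information is known to imply several indecomposability properties of the free group factors, namely absence of property $\Gamma$ \cite{nongamma} and, for at least three variables, primeness \cite{dabioana}. Constructions of exactly free variables have needed much more. Guionnet and Shlyakhtenko \cite{transport} treat small analytic perturbations of the semicircular law, and \cite{convex}, \cite{jekel} treat regular convex potentials. The recent isomorphism theorems \cite{openai}, \cite{shl} start from algebras which are already free products. All of these arguments use smooth vector fields. Without smoothness, free variables have been found in larger algebras: by the liberation process \cite{mutual}, by the couplings in the free Talagrand inequalities \cite{bv}, \cite{pathspace}, or in an ultrapower \cite{popa}.

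We show that neither smoothness nor a larger algebra is needed.

\begin{thm*}
Let $A,B$ be diffuse W$^*$-subalgebras of a tracial W$^*$-probability space with separable predual, and suppose that $\varphi^*(A:B)<\infty$. Then there is a unitary $U\in W^*(A\vee B)$ such that $UAU^*$ and $B$ are free, and
\begin{equation*}
|U-1|_2\le 10\,\varphi^*(A:B)^{1/2}.
\end{equation*}
\end{thm*}

\noindent In particular $W^*(A\vee B)$ contains the free product $A*B$. The minimum of $\varphi^*$ over the unitary conjugates of $A$ is always $0$ or $\infty$, and a pair with small liberation gradient is close to a free pair in its own algebra.

For the free difference quotient we obtain a free Knothe--Rosenblatt map. Triangular transport was previously constructed by Jekel \cite{jekel} for convex free Gibbs laws.

\begin{thm*}
Let $X_1,\dots,X_n$ be bounded self-adjoint variables with finite free Fisher information and conjugate variables $\xi_1,\dots,\xi_n$. Then there is a free $(0,1)$-semicircular family $S_1,\dots,S_n$ with $S_k\in W^*(X_1,\dots,X_k)$ and
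\begin{equation*}
|S_k-X_k|_2\le\bigl(1+40\norm{X_k}^2\bigr)|\xi_k-X_k|_2 .
\end{equation*}
\end{thm*}

\noindent The maps in \cite{transport}, \cite{convex}, \cite{jekel} are isomorphisms. Ours are only embeddings, and under our hypothesis this cannot be improved (see \ref{final}). The proofs do not use microstates, so they also cover algebras which do not embed in $R^\omega$.

The argument has two parts. In the first we minimize $\varphi^*$ along the unitary orbit of $A$. The failure of coassociativity of $\delta_{A:B}$ acts as positive curvature and excludes nonzero critical values, provided the gradient is differentiable. We force differentiability by perturbing with auxiliary free semicircular variables. In the second part we find such variables inside $W^*(A\vee B)$. We reveal $A$ gradually along a continuous flag of projections. The liberation gradient shows that the next increment of the flag cannot be predicted from what has been revealed. We normalize the unpredictable part and prove a subordination formula for the resulting process. This formula implies exact freeness.

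There are five sections.

Section 1 collects the algebraic properties of $\delta_{A:B}$, including the curvature inequality.

Section 2 proves the first theorem when auxiliary free variables are allowed.

Section 3 contains the subordination formula, which characterizes free Poisson elements.

Section 4 applies it to construct semicircular families in $W^*(A\vee B)$.

Section 5 removes the auxiliary variables and deduces the transport theorem.

\section{Derivations and liberation gradients}

\noindent We begin with integration by parts for $\delta_{A:B}$ and two of its consequences.

\begin{rmk}
Traces are faithful normal states, and subalgebras other than corners are unital. We write $|\cdot|_p$ for the $L^p$-norm, $\langle x,y\rangle=\tau(y^*x)$, and $E_N$ for the trace preserving conditional expectation onto $W^*(N)$. On $M\otimes M$ we use
\begin{gather*}
x(a\otimes b)y=xa\otimes by,\qquad (a\otimes b)\sh(p\otimes p')=ap\otimes p'b,\\
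(a\otimes b)^*=a^*\otimes b^*,\qquad \sigma(a\otimes b)=b\otimes a .
\end{gather*}
Thus $\sh$ is the product of $M\overline\otimes M^{op}$. If $\partial$ is a derivation, then so is $x\mapsto\partial x\sh T$. We put $x^L=(\tau\otimes\id)\partial x$ and $x^R=(\id\otimes\tau)\partial x$. The following computation goes back to \cite{fisher}.
\end{rmk}

\begin{lem}\label{parts}
Let $\A\subset M$ be a $*$-subalgebra and $\partial:\A\to\A\otimes\A$ a derivation. Suppose $\xi\in L^2(W^*(\A))$ satisfies $\tau(\xi x)=\ttau(\partial x)$ on $\A$. Define
\begin{equation*}
\dv(p\otimes p')=p'\xi p-p'p^L-(p')^Rp\qquad(p,p'\in\A).
\end{equation*}
Then $\partial$ is closable in $L^2$, and
\begin{equation}\label{ibp}
\ttau(\overline\partial x\sh T)=\tau(\dv(T)x)\qquad(x\in\mathfrak D(\overline\partial),\ T\in\A\otimes\A).
\end{equation}
\end{lem}

\begin{proof}
For $x\in\A$ the product rule gives
\begin{equation}\label{three}
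\tau(\xi pxp')=\tau(p^Lxp')+\ttau\bigl(\partial x\sh(p\otimes p')\bigr)+\tau\bigl(px(p')^R\bigr).
\end{equation}
This is \eqref{ibp} on $\A$. Hence $\partial^*$ is densely defined, and \eqref{ibp} passes to the closure.
\end{proof}

\begin{rmk}\label{gradient}
Let $A,B\subset M$ be $*$-subalgebras, and let $\rho$ map their algebraic free product onto $A\vee B$. Define $\delta=\delta_{A:B}$ first on the algebraic free product, with values in $(A\vee B)^{\otimes2}$. We say that $j=j(A:B)$ \emph{exists} if $j\in L^2(W^*(A\vee B))$ and $\tau(j\rho(f))=\ttau(\delta f)$ for all $f$. Otherwise we put $|j(A:B)|_2=\infty$. In either case
\begin{equation}\label{sup}
|j(A:B)|_2^2=\sup_f\bigl\{2\re\ttau(\delta f)-|\rho(f)|_2^2\bigr\}.
\end{equation}
If $j$ exists, the computation \eqref{three} shows that $\delta f$ depends only on $\rho(f)$. So $\delta$ is then a closable derivation on $A\vee B$, and algebraic freeness need not be assumed. Write $\delta'=\delta_{B:A}$. We will use the following elementary facts from \cite{mutual}.
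\begin{enumerate}
\item $\delta x+\delta'x=x\otimes1-1\otimes x$. Hence $j(B:A)=-j$, and $\overline\delta,\overline{\delta'}$ have the same domain.
\item $\delta(x^*)=-\sigma(\delta x)^*$. Hence $j^*=-j$. Also $\tau(j)=0$.
\item $j(A_1:B_1)=E_{A_1\vee B_1}(j)$ if $A_1\subset A$ and $B_1\subset B$. Passing to weak closures does not change $j$.
\item $j=0$ if and only if $A$ and $B$ are free.
\end{enumerate}
For the free difference quotient, coassociativity makes the derivative of the conjugate variable symmetric \cite{spde}. For $\delta$ there is an antisymmetric part, which gives a lower bound.
\end{rmk}

\begin{prop}\label{curvature}
Suppose that $j=j(A:B)$ exists and lies in $\mathfrak D(\overline\delta)$. Then
\begin{equation*}
\overline{\delta'}j=-(\overline\delta j)^*\qquad\text{and}\qquad 2|\overline{\delta'}j|_2^2\ge|j|_2^2 .
\end{equation*}
\end{prop}

\begin{proof}
The map $(\delta\otimes\id)\delta-(\id\otimes\delta)\delta$ is a derivation. It vanishes on $B$ and sends $a\in A$ to $a\otimes1\otimes1-1\otimes1\otimes a$. So it equals $\delta$ with a $1$ inserted in the middle. Applying $\tau\otimes\id\otimes\tau$ gives
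\begin{equation}\label{defect}
(x^R)^L-(x^L)^R=\tau(jx)1 .
\end{equation}
For $p,q\in A\vee B$ put $H(p,q)=\ttau(\overline\delta j\sh(p\otimes q))$. By \eqref{ibp} and the identity $\tau(jxy)=\tau(x^Ly)+\tau(xy^R)$,
\begin{align*}
H(p,q)&=\tau(qjpj)-\tau(jqp^L)-\tau(jq^Rp)\\
&=\tau(qjpj)-\tau(q^Lp^L)-\tau(q^Rp^R)-\tau\bigl(q(p^L)^R\bigr)-\tau\bigl((q^R)^Lp\bigr).
\end{align*}
The first three terms are symmetric in $p,q$. So \eqref{defect} gives $H(p,q)-H(q,p)=\tau(jp)\tau(q)-\tau(p)\tau(jq)$, that is,
\begin{equation*}
\overline\delta j-\sigma(\overline\delta j)=j\otimes1-1\otimes j .
\end{equation*}
Thus $\overline{\delta'}j=-\sigma(\overline\delta j)$, and $\sigma(\overline\delta j)=(\overline\delta j)^*$ by \ref{gradient}(ii). Taking norms in the last display gives $2|\overline{\delta'}j|_2\ge\sqrt2\,|j|_2$.
\end{proof}

\begin{lem}\label{enlarge}
Let $A,B$ be W$^*$-subalgebras which generate $M$. Suppose that $A$ is diffuse and $j(A:B)$ exists. Then there is a diffuse maximal abelian subalgebra $C\subset M$ with $j(A\vee C:B)=j(A:B)$.
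\end{lem}

\begin{proof}
Choose a diffuse abelian $A_0\subset A$ and a maximal abelian $C\supset A_0$ in $M$. Let $z\in C$. By Kaplansky's theorem there are $x_n\in A\vee B$ with $\norm{x_n}\le\norm z$ and $|x_n-z|_2\to0$. Let $e_1,\dots,e_m\in A_0$ be a partition of unity into projections of trace $1/m$, and put $z_n=\sum_ie_ix_ne_i$. Then $\norm{z_n}\le\norm z$ and $|z_n-z|_2\le|x_n-z|_2$. Moreover
\begin{equation*}
\delta'z_n=\Bigl(\sum_ie_i\otimes e_i\Bigr)\sh\delta'x_n ,
\end{equation*}
and the first factor is a projection of trace $1/m$. Taking $m=m(n)$ large, we get $|\delta'z_n|_2\to0$.

Given a word $w$ with letters in $A\cup C\cup B$, replace each letter from $C$ by such a sequence. Let $w_n$ be the resulting element of $A\vee B$. In the identity $-\tau(jw_n)=\ttau(\delta'w_n)$, the terms in which $\delta'$ falls on a replaced letter tend to $0$. The limit is therefore $-\tau(jw)=\ttau(\delta_{B:A\vee C}\,w)$.
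\end{proof}

\section{Liberation with auxiliary free variables}

\noindent In this section we construct the liberating unitary in a free product with $L(\mathbb F_\infty)$. The scheme is a proximal iteration, in the spirit of \cite{jko} and \cite{ov}. In the two lemmas, $A,B$ are W$^*$-subalgebras for which $j=j(A:B)$ exists, and $\A=A\vee B$.

\begin{lem}\label{drift}
Suppose $j\in\mathfrak D(\overline\delta)$, and let $K=-K^*\in\A$. Then, as $t\to0$,
\begin{equation*}
|j(e^{tK}Ae^{-tK}:B)|_2^2\le|j|_2^2-2t\re\langle\delta'K,\overline{\delta'}j\rangle+O(t^2).
\end{equation*}
\end{lem}

\begin{proof}
Let $\mathcal S$ be the Banach algebra completion of $\A$ for $\norm x+\norm{\delta x}^\wedge$, where $\norm{\cdot}^\wedge$ is the projective norm on $M\widehat\otimes M$. The image of $\mathcal S$ in $M$ is an algebra on which $\overline\delta$ is defined and is a derivation. The Banach algebra $(\mathcal S\widehat\otimes\mathcal S,\sh)$ maps contractively to $M\overline\otimes M^{op}$. The map $\dv$ extends to a bounded map from $\mathcal S\widehat\otimes\mathcal S$ to $L^2(M)$, and \eqref{ibp} remains valid.

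Put $V=e^{tK}$. The series $\sum_nt^n\delta(K^n)/n!$ for $\overline\delta V$ converges in $\mathcal S\widehat\otimes\mathcal S$. In that algebra,
\begin{equation*}
J_t:=V\otimes V^*-(\overline\delta V)V^*=1\otimes1+t\,\delta'K+O(t^2).
\end{equation*}
So $J_t$ is invertible for small $t$. For $a\in VAV^*$ the product rule gives $\overline\delta a=(a\otimes1-1\otimes a)\sh J_t$. Hence $x\mapsto\overline\delta x\sh J_t^{-1}$ restricts to $\delta_{VAV^*:B}$. By \eqref{ibp}, $j(VAV^*:B)$ exists and is a conditional expectation of
\begin{equation*}
\dv(J_t^{-1})=j-t\dv(\delta'K)+O(t^2).
\end{equation*}
Finally, by \eqref{ibp} and Proposition \ref{curvature},
\begin{equation*}
\langle\dv(\delta'K),j\rangle=-\ttau(\overline\delta j\sh\delta'K)=\lang\delta'K,\overline{\delta'}j\rangle .\qedhere
\end{equation*}
\end{proof}

\begin{lem}\label{noise}
Let $S$ be a $(0,1)$-semicircular element free from $\A$, and let $V_t=(1+itS)(1-itS)^{-1}$. If there is $\kappa>0$ such that
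\begin{equation*}
|j(V_tAV_t^*:B)|_2^2\ge|j|_2^2-\kappa t^2\qquad(0<t<1/2),
\end{equation*}
then $j\in\mathfrak D(\overline\delta)$.
\end{lem}

\begin{proof}
Write $V=V_t$ and $E=E_{\A}$. Let $\mathcal R$ be the algebra generated by $S$ and $(1\pm itS)^{-1}$. Extend $\delta,\delta'$ to derivations $\widetilde\delta,\widetilde\delta'$ of $\A\vee\mathcal R$ which vanish on $\mathcal R$. By Voiculescu's coalgebra morphism lemma (\cite{coalgebra}; see \cite[Lemma 2.5]{curran}), $E$ maps $\A\vee\mathcal R$ into $\A$, and
\begin{equation}\label{morphism}
(E\otimes E)\circ\widetilde\delta=\delta\circ E,\qquad(E\otimes E)\circ\widetilde\delta'=\delta'\circ E .
\end{equation}
Since $\widetilde\delta'$ restricts to $\delta_{B:VAV^*}$, the second identity shows that $j_t:=j(VAV^*:B)$ is the conditional expectation of $j$ onto $W^*(VAV^*\vee B)$. So $|j-j_t|_2^2\le\kappa t^2$. Choose $P\in VAV^*\vee B$ with $|P-j|_2^2\le(\kappa+1)t^2$, and put $Q=E(P)\in\A$. Then
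\begin{equation}\label{pyth}
|Q-j|_2^2+|P-Q|_2^2\le(\kappa+1)t^2 .
\end{equation}

Let $\partial=\partial_{S:\A}$ be the free difference quotient, whose conjugate variable is $S$. Define a derivation $d$ on $\A\vee\mathcal R$ by
\begin{equation*}
dx=-\frac1{2it}\,\partial x\sh\bigl((1+itS)\otimes(1-itS)\bigr).
\end{equation*}
Since $\partial V=2it\,(1-itS)^{-1}\otimes(1-itS)^{-1}$, we have $dV=-V\otimes1$ and $dV^*=1\otimes V^*$. As $d$ vanishes on $\A$, it agrees with $\widetilde\delta$ on $VAV^*\vee B$. By Lemma \ref{parts}, $\ttau(dx)=\tau(\eta x)$, where
\begin{equation*}
\eta=-\frac1{2it}\bigl(S+t^2(S^3-2S)\bigr),\qquad\tau(\eta)=0,\qquad|\eta|_2\le1/t .
\end{equation*}
Using \eqref{morphism}, we get for $p,p'\in\A$
\begin{equation*}
\ttau\bigl(\delta Q\sh(p\otimes p')\bigr)=\ttau\bigl(d(pPp')\bigr)=\tau(p'\eta p\,P).
\end{equation*}
By freeness, $p\otimes p'\mapsto p'\eta p$ is $|\eta|_2$ times an isometry of $L^2(\A)\otimes L^2(\A)$ into $L^2(\A)^\perp$. Hence $|\delta Q|_2\le|P-Q|_2/t$. By \eqref{pyth}, $Q\to j$ as $t\to0$ while $|\delta Q|_2$ stays bounded. The graph of $\overline\delta$ is weakly closed, so $j\in\mathfrak D(\overline\delta)$.
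\end{proof}

\begin{rmk}
We will use Stegall's variational principle \cite{stegall} in the following form. Let $\Psi\not\equiv+\infty$ be a lower semicontinuous function from the closed unit ball of a Hilbert space to $[0,+\infty]$. Then there are vectors $\ell$ of arbitrarily small norm for which $\Psi+\re\langle\cdot,\ell\rangle$ attains its minimum.
\end{rmk}

\begin{prop}\label{outside}
Let $A,B\subset N$ be W$^*$-subalgebras of a tracial W$^*$-probability space, and suppose that $j(A:B)$ exists. Then there is a unitary $U\in N*L(\mathbb F_\infty)$ such that $UAU^*$ and $B$ are free and $|U-1|_2\le9|j(A:B)|_2$.
\end{prop}

\begin{proof}
Let $\widetilde N$ be generated by $N$ and an uncountable semicircular family free from $N$. Each element of $L^2(\widetilde N)$ involves only countably many of these generators, so it suffices to find $U$ in $\widetilde N$. The unitaries form a closed subset of $L^2(\widetilde N)$. On this set $F(U)=|j(UAU^*:B)|_2$ is lower semicontinuous, by \eqref{sup}.

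We claim that if $0<F(U_0)<\infty$, then there is a unitary $U_1$ with
\begin{equation}\label{halve}
F(U_1)\le\tfrac12F(U_0),\qquad|U_1-U_0|_2\le\tfrac92F(U_0).
\end{equation}
Given $\epsilon>0$, Stegall's principle gives $\ell$ with $|\ell|_2\le\epsilon$ and a unitary $U_1$ which minimizes
\begin{equation*}
F(U)^2+\tfrac1{20}|U-U_0|_2^2+\re\langle U,\ell\rangle .
\end{equation*}
Put $r=|U_1-U_0|_2$. Comparison with $U_0$ gives $r^2\le20(F(U_0)^2+2\epsilon)$ and $F(U_1)<\infty$. Let $A_1=U_1AU_1^*$, let $j$ and $\delta$ now refer to the pair $(A_1,B)$, and put $y=\ell-\frac1{10}U_0$. Comparison with $VU_1$ gives
\begin{equation}\label{minimal}
|j(VA_1V^*:B)|_2^2\ge|j|_2^2-\re\langle(V-1)U_1,y\rangle
\end{equation}
for every unitary $V\in\widetilde N$.

First take $V=V_t$ as in Lemma \ref{noise}, where $S$ is a generator not involved in $U_1$ or $y$. Then $\langle(V_t-1)U_1,y\rangle=(\tau(V_t)-1)\langle U_1,y\rangle=O(t^2)$. So $j\in\mathfrak D(\overline\delta)$.

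Next take $V=e^{tK}$ with $K=-K^*\in A_1\vee B$, and let $t\downarrow0$. Since $\re\langle KU_1,U_1\rangle=0$, Lemma \ref{drift} and \eqref{minimal} give
\begin{equation*}
2\re\langle\delta'K,\overline{\delta'}j\rangle\le\re\langle KU_1,y+\tfrac1{10}U_1\rangle\le|K|_2\bigl(\tfrac r{10}+\epsilon\bigr).
\end{equation*}
By \ref{gradient}(i) and (ii), we may let $K$ tend to $j$ in the graph norm. Proposition \ref{curvature} then yields $F(U_1)\le r/10+\epsilon$. Since $\sqrt{20}<9/2$, the claim follows for small $\epsilon$.

Now iterate \eqref{halve}, starting from $1$ and stopping if $F$ vanishes. The unitaries converge in $L^2$ to a unitary $U$ with $|U-1|_2\le9F(1)$ and $F(U)=0$.
\end{proof}

\section{Analytic subordination along a filtration}

\noindent Watanabe \cite{watanabe} characterized the Poisson process by its compensator. Here we prove a free analogue; for free Brownian motion see \cite{bcg}. The resolvent computation is a continuous version of the derivation of the Marchenko--Pastur law by rank one updates (cf. \cite{baizhou}).

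\begin{rmk}\label{predictable}
Let $C=L^\infty[0,1]$ be maximal abelian in $M$, with $\tau|_C$ given by Lebesgue measure. Write $q_\Omega\in C$ for the indicator of a Borel set $\Omega$, and $q_t=q_{(0,t]}$. Let $(M_t)_{0\le t\le1}$ be increasing W$^*$-subalgebras with $q_t\in M_t$.

Let $\PP_0\subset L^\infty[0,1]\overline\otimes M$ be the $*$-algebra of step functions $K=\sum_I1_IK_I$, where $I=(r,r']$ runs over a finite partition of $(0,1]$ and $K_I\in M_r$. Let $\PP$ be its weak closure, with trace $\widehat\tau(K)=\int_0^1\tau(K_t)\,dt$. The formula
\begin{equation*}
\pi(K)\eta=\sum_IK_I\,\eta\,q_I
\end{equation*}
defines a $*$-representation of $\PP_0$ on $L^2(M)$. Let $\HH$ be the closure of $\pi(\PP_0)1$. Note that $cq_t\in L^2(M_t)$ for all $c\in\HH$.
\end{rmk}

\begin{rmk}\label{isotropic}
For the rest of this section fix $0\le s<s'\le1$, a nonzero projection $f\in M_s$, and a Borel set $\Omega\subset(s,s']$ with $|\Omega|=\tau(f)$. Put $\phi(x)=\tau(fxf)/\tau(f)$ and $Q=fM_sf$. We assume that $c\in\HH$ satisfies
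\begin{equation}\label{iso}
\langle\pi(K)c,c\rangle=\int_\Omega\phi(K_t)\,dt\qquad(K\in\PP_0).
\end{equation}
It follows that $c=fcq_\Omega$. Put
\begin{equation*}
X_t=cq_tc^*\in L^1(fM_tf),\qquad X=X_{s'}=cc^*,\qquad\lambda(t)=|\Omega\cap(0,t]|/\tau(f).
\end{equation*}
Then $X_s=0$, $\lambda(s)=0$ and $\lambda(s')=1$. For $s\le r<r'\le s'$, \eqref{iso} gives
\begin{equation}\label{compensator}
E_{M_r}(X_{r'}-X_r)=(\lambda(r')-\lambda(r))f .
\end{equation}
We do not yet know that $c$ is bounded, so we compute in the algebra of affiliated operators. We apply $\phi$, $\pi$ and conditional expectations entrywise to $k\times k$ matrices, and write $c$ for $1_k\otimes c$. Resolvents are taken in the corner $M_k(fMf)$, and $\mathbb E$ denotes the expectation of this corner onto $M_k(Q)$.
\end{rmk}

\begin{lem}\label{concentration}
Fix $t\in(s,s']$, and let $\mathcal I_n$ be the partition of $(s,t]$ into $2^n$ equal intervals $I=(r,r']$. Let $r\mapsto R_r\in M_k(fM_rf)$ be bounded and $L^2$-continuous on $[s,t]$. Then
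\begin{equation*}
\lim_{n\to\infty}\Bigl|\sum_{I\in\mathcal I_n}\bigl(q_Ic^*R_rcq_I-\phi(R_r)q_{I\cap\Omega}\bigr)\Bigr|_1=0 .
\end{equation*}
\end{lem}

\begin{proof}
We may assume $k=1$. For $K\in\PP_0$ supported in $(s,t]$, regard $\phi(K):u\mapsto\phi(K_u)$ as an element of $C$, and put
\begin{equation*}
\Xi_n(K)=\sum_{I\in\mathcal I_n}q_Ic^*(\pi(K)c)q_I-\phi(K)q_\Omega .
\end{equation*}
By \eqref{iso}, $|\Xi_n(K)|_1\le\kappa\,\widehat\tau(K^*K)^{1/2}$ with $\kappa$ independent of $n$ and $K$. Since $C$ is maximal abelian, the sum converges in $L^1$ to $E_C(c^*\pi(K)c)$. This equals $\phi(K)q_\Omega$, by \eqref{iso} applied to $K1_J$ for intervals $J$. So $\Xi_n(K)\to0$ for each fixed $K$.

The expression in the statement is $|\Xi_n(K^n)|_1$, where $K^n=\sum_{I\in\mathcal I_n}1_IR_r$. The sequence $K^n$ is Cauchy in $L^2(\PP)$. Writing $\Xi_n(K^n)=\Xi_n(K^l)+\Xi_n(K^n-K^l)$ finishes the proof.
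\end{proof}

\begin{prop}\label{subordination}
Let $\beta\in M_k(Q)$ with $\im\beta\ge4$, and put $\gamma=(1-\phi(\beta^{-1}))^{-1}\in M_k(\C)$. Then
\begin{equation*}
\mathbb E\,(\beta+\gamma-X)^{-1}=\beta^{-1}.
\end{equation*}
\end{prop}

\begin{proof}
Put $g=\phi(\beta^{-1})$, so that $\norm g\le1/4$ and $\norm\gamma\le4/3$. For $s\le r\le s'$ define
\begin{equation*}
\beta_r=\beta+\lambda(r)\gamma,\qquad R_r=(\beta_r-X_r)^{-1},\qquad g_r=\phi(R_r),\qquad\gamma_r=(1-g_r)^{-1}.
\end{equation*}
Since $\im\beta_r\ge2$, we have $\norm{R_r}\le1/2$ and $\norm{\gamma_r}\le2$. By the resolvent identity $r\mapsto R_r$ is Lipschitz in $L^1$, hence continuous in $L^2$. We will show that
\begin{equation}\label{evolution}
\mathbb E(R_t)-\beta^{-1}=\int_s^t\mathbb E\bigl(R_r(\gamma_r-\gamma)R_r\bigr)\,d\lambda(r).
\end{equation}
Granting this, apply $\phi$ and use $\gamma_r-\gamma=\gamma_r(g_r-g)\gamma$. We get $\sup_t\norm{g_t-g}\le\frac23\sup_r\norm{g_r-g}$. So $\gamma_r=\gamma$ for all $r$, and \eqref{evolution} at $t=s'$ is the assertion.

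To prove \eqref{evolution}, let $I=(r,r']\in\mathcal I_n$. Put $c_I=cq_I$ and $e_I=q_{I\cap\Omega}$, and define
\begin{equation*}
\widetilde R_I=(\beta_r-X_{r'})^{-1},\qquad\Theta_I=e_I+c_I^*\widetilde R_Ic_I,\qquad\epsilon_I=c_I^*R_rc_I-g_re_I .
\end{equation*}
From $\widetilde R_I-R_r=\widetilde R_Ic_Ic_I^*R_r=R_rc_Ic_I^*\widetilde R_I$ we obtain
\begin{equation}\label{update}
\widetilde R_I-R_r=R_rc_I\Theta_Ic_I^*R_r,\qquad\Theta_I(e_I-c_I^*R_rc_I)=e_I .
\end{equation}

The $\Theta_I$ are bounded, uniformly in $I$ and $n$. Indeed, $c_I=X_{r'}^{1/2}v$ for a contraction $v$. With $G=(i-X_{r'})^{-1}$ we have
\begin{equation*}
\widetilde R_I=G+G(i-\beta_r)G+G(i-\beta_r)\widetilde R_I(i-\beta_r)G,
\end{equation*}
and both $X_{r'}^{1/2}G$ and $X_{r'}G$ are contractions.

The second identity in \eqref{update} gives
\begin{equation*}
\Delta_I:=\Theta_I-\gamma_re_I=\Theta_I\epsilon_I\gamma_r .
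\end{equation*}
So the block diagonal operator $\Delta=\sum_I\Delta_I$ is uniformly bounded, and $|\Delta|_1\to0$ by Lemma \ref{concentration}. Since $c$ is a fixed vector of $L^2$, it follows that $|c\Delta|_2\to0$. Therefore
\begin{equation*}
\sum_I|R_rc_I\Delta_Ic_I^*R_r|_1\le\sum_I|c_I\Delta_I|_2|c_I|_2\le|c\Delta|_2|c|_2\longrightarrow0 .
\end{equation*}
The scalar matrix $\gamma_r$ commutes with $c_I$, so \eqref{compensator} gives
\begin{equation*}
\mathbb E(R_rc_I\gamma_rc_I^*R_r)=(\lambda(r')-\lambda(r))\,\mathbb E(R_r\gamma_rR_r).
\end{equation*}
Finally, with an error measured in $L^1$,
\begin{equation*}
R_{r'}-\widetilde R_I=-(\lambda(r')-\lambda(r))R_r\gamma R_r+O(|I|^2).
\end{equation*}
Summing $\mathbb E(R_{r'}-R_r)$ over $I\in\mathcal I_n$ and letting $n\to\infty$ gives \eqref{evolution}.
\end{proof}

\begin{thm}\label{poisson}
Under the assumptions of \ref{isotropic}, $X$ is bounded. In $(fMf,\phi)$ it has the free Poisson distribution of rate $1$ and is free from $Q$.
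\end{thm}

\begin{proof}
For scalar $\beta=z$, Proposition \ref{subordination} reads $\phi\bigl((z+(1-z^{-1})^{-1}-X)^{-1}\bigr)=z^{-1}$. So the Cauchy transform of $X$ agrees on an open set with that of the free Poisson law of rate $1$. Hence $X$ has this law and is bounded.

For general $k$, put $b=\beta^{-1}$. The proposition becomes
\begin{equation*}
\mathbb E\Bigl[b\bigl(1+((1-\phi(b))^{-1}-X)b\bigr)^{-1}\Bigr]=b ,
\end{equation*}
and by analytic continuation this holds for all $b$ near $0$ in $M_k(Q)$. Thus the $M_k(Q)$-valued $R$-transform \cite{operations} of $X$ is $(1-\phi(b))^{-1}$. Take $b$ supported on the superdiagonal. We find that the $Q$-valued free cumulant of $(Xb_1,\dots,Xb_{k-1},X)$ is $\phi(b_1)\cdots\phi(b_{k-1})$. These are the cumulants of a free Poisson element which is free from $Q$ \cite{nss}, and they determine the joint distribution of $X$ and $Q$.
\end{proof}

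\section{Semicircular families from the liberation gradient}

\noindent We now use the liberation gradient to produce vectors satisfying \eqref{iso}. This step is modeled on the innovation process of classical filtering theory.

\begin{rmk}\label{setup}
Let $A,B$ be diffuse W$^*$-subalgebras which generate $M$, where $M$ has separable predual. Suppose that $j=j(A:B)$ exists. We also assume that each of $A$ and $B$ contains a maximal abelian subalgebra of $M$. Lemma \ref{enlarge} will allow us to remove this assumption. Let $C\subset A$ be such a subalgebra, identified with $L^\infty[0,1]$, and put
\begin{equation*}
M_t=W^*(B\cup q_tAq_t).
\end{equation*}
This is a filtration as in \ref{predictable}, and $\bigcup_{t<1}M_t$ is weakly dense in $M$.
\end{rmk}

\begin{lem}\label{irreducible}
If $t>0$ then $M_t'\cap M=\C$. In particular $M_t$ is a II$_1$ factor.
\end{lem}

\begin{proof}
Let $z\in M_t'\cap M$. Then $z\in B$, since $B$ contains a maximal abelian subalgebra of $M$. Also $zq_t$ commutes with $C$, so $zq_t\in A$. Computing $\delta(zq_t)$ in both ways gives
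\begin{equation*}
zq_t\otimes1-z\otimes q_t=zq_t\otimes1-1\otimes zq_t .
\end{equation*}
So $z\otimes q_t=1\otimes zq_t$, and $z$ is a scalar.
\end{proof}

\begin{lem}\label{unpredictable}
For every $K\in\PP_0$,
\begin{equation*}
\Bigl|\int_0^1\tau\bigl(K_t(1-q_t)\bigr)\,dt\Bigr|\le(1+|j|_2)\,|\pi(K)1|_2 .
\end{equation*}
\end{lem}

\begin{proof}
Let $I=(r,r']$, $p=1-q_r$ and $p'=q_I$. The derivation $x\mapsto\delta x\sh(p\otimes p')$ vanishes on $B$ and on $q_rAq_r$, hence on the algebra they generate. Also $p^L=\tau(p)-p$ and $(p')^R=p'-\tau(p')$. So \eqref{three} gives
\begin{equation*}
\tau(jpxp')=\tau(p)\tau(xp')-\tau(px)\tau(p')
\end{equation*}
on that algebra, and by normality for all $x\in M_r$. With $x=K_I$ this says
\begin{equation*}
|I|\,\tau\bigl(K_I(1-q_r)\bigr)=\tau(y_IK_Iq_I),\qquad y_I=(1-r)q_I-q_Ij(1-q_r).
\end{equation*}
Let $y=\sum_Iy_I$. The $y_I$ have orthogonal left supports, so $|y|_2\le1+|j|_2$. Moreover
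\begin{equation*}
\sum_I|I|\,\tau\bigl(K_I(1-q_r)\bigr)=\tau\bigl(y\,\pi(K)1\bigr).
\end{equation*}
Refining the partition does not change $\pi(K)1$, and the left side tends to the integral.
\end{proof}

\begin{prop}\label{innovation}
Let $0<s<s'\le1$. Then there are $m\in\mathbb N$, a projection $f\in M_s$ of trace $1/m$, a Borel set $\Omega\subset(s,s']$ of measure $1/m$, and $c\in\HH$ such that \eqref{iso} holds.
\end{prop}

\begin{proof}
Define $h\in\PP$ by $h_t=1_{(s,s']}(t)(1-q_t)$, so that $\widehat\tau(h)>0$. Let $\mathcal G$ be the closure of
\begin{equation*}
\{(\pi(K)1,Kh):K\in\PP_0\}\subset\HH\oplus L^2(\PP).
\end{equation*}
Lemma \ref{unpredictable}, applied to $K1_{(s,s']}$, shows that $|\widehat\tau(\eta)|\le(1+|j|_2)|\xi|_2$ for all $(\xi,\eta)\in\mathcal G$. Hence $(1,h)\in\mathcal G$ but $(0,h)\notin\mathcal G$. So the orthogonal projection onto $\mathcal G$ has a nonzero off-diagonal corner $T:L^2(\PP)\to\HH$.

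Since $\mathcal G$ is invariant under $\PP_0$, the operator $T$ intertwines left multiplication with $\pi$. So does the partial isometry $W$ in its polar decomposition. Therefore $W^*W$ is right multiplication by a nonzero projection $e\in\PP$. As $T$ vanishes on functions supported outside $(s,s']$, we have $e\le1_{(s,s']}$.

For $m$ large there is a set $\Omega\subset(s,s']$ of measure $1/m$ on which $\tau(e_t)\ge1/m$. Let $f\in M_s$ be a projection of trace $1/m$. The algebra $\PP1_{(s,1]}$ lies between $L^\infty(s,1]\overline\otimes M_s$ and $L^\infty(s,1]\overline\otimes M$. By Lemma \ref{irreducible} its center is $L^\infty(s,1]$, and its center-valued trace sends $K$ to $t\mapsto\tau(K_t)$. So there is $v\in\PP$ with $vv^*=1_\Omega f$ and $v^*v\le e$. Put $c=\sqrt m\,Wv$. Then
\begin{equation*}
\langle\pi(K)c,c\rangle=m\,\widehat\tau(v^*Kv)=m\int_\Omega\tau(K_tf)\,dt .\qedhere
\end{equation*}
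\end{proof}

\begin{thm}\label{supply}
In the setting of \ref{setup}, let $0<s<s'\le1$. Then $M_{s'}$ contains an infinite free semicircular family which is free from $M_s$.
\end{thm}

\begin{proof}
By Proposition \ref{innovation} and Theorem \ref{poisson}, $fM_{s'}f$ contains an element with non-atomic distribution which is free from the II$_1$ factor $Q=fM_sf$. So it contains a Haar unitary $w$ free from $Q$. The algebras $w^nQw^{-n}$, $n\ge0$, are free and diffuse. Hence $fM_{s'}f$ contains an infinite semicircular family free from $Q$.

Using matrix units of $M_s$, identify $M_s\subset M_{s'}$ with $M_m(Q)\subset M_m(fM_{s'}f)$. Form self-adjoint $m\times m$ matrices with free semicircular and circular entries taken from this family. By Voiculescu's matrix model \cite{frv}, \cite{nss}, these matrices are a free semicircular family which is free from $M_m(Q)$.
\end{proof}

\section{Liberation by inner automorphisms}

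\noindent Proposition \ref{outside} and Theorem \ref{supply} together liberate a large corner of $A$. We then enlarge this corner step by step, using the following lemma.

\begin{lem}\label{corner}
Let $A,B\subset N\subset M$ be W$^*$-subalgebras, let $q\in A$ be a projection, and put $p=1-q\ne0$. Suppose that $B$ is free from $D=qAq+\C p$. Let $W\in pMp$ be a Haar unitary which is free from $pNp$, and put $u=q+W$. Then $B$ is free from $uAu^*$.
\end{lem}

\begin{proof}
Note that $u$ commutes with $D$. We show that $N$ and $uAu^*$ are free with amalgamation over $D$. The kernel of $E_D$ in $uAu^*$ is spanned by elements of three kinds:
\begin{equation*}
Wa\quad(a\in pAq),\qquad aW^*\quad(a\in qAp),\qquad WaW^*\quad(a\in pAp,\ \tau(a)=0).
\end{equation*}
Consider a product $x_1n_1x_2\cdots n_{l-1}x_l$ of such elements $x_i$, with $n_i\in N\cap\ker E_D$. It is a word in $W^{\pm1}$ with coefficients in $N$. A coefficient between two opposite powers of $W$ has one of the forms
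\begin{equation*}
pn_ip,\qquad a\quad(a\in pAp,\ \tau(a)=0),\qquad an_ia'\quad(a\in pAq,\ a'\in qAp).
\end{equation*}
Each has trace zero, because $p\in D$ and $a'a\in D$. By freeness of $W$ from $pNp$, the product has zero expectation onto $N$. This proves freeness over $D$. Since $B\subset N$ is free from $D$, it follows that $B$ is free from $uAu^*$ (see \cite{nss}).
\end{proof}

\begin{thm}\label{main}
Let $A,B$ be diffuse W$^*$-subalgebras of a tracial W$^*$-probability space with separable predual, and suppose that $j=j(A:B)$ exists. Then there is a unitary $U\in W^*(A\vee B)$ such that $UAU^*$ and $B$ are free and $|U-1|_2\le10|j|_2$.
\end{thm}

\begin{proof}
We may assume that $M=W^*(A\vee B)$ and $j\ne0$. By Lemma \ref{enlarge} we can enlarge $A$, and then $B$, without changing $j$, so that \ref{setup} applies. The conclusion for the larger algebras implies it for the original ones.

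Choose $0<t_1<t_2<\cdots$ tending to $1$, with $2(1-t_1)^{1/2}\le|j|_2$. Put
\begin{equation*}
p_k=1-q_{t_k},\qquad A_k=q_{t_k}Aq_{t_k}+\C p_k,\qquad N_k=M_{t_k}.
\end{equation*}
The $A_k$ increase to a weakly dense subalgebra of $A$, and $A_k,B\subset N_k$. By Theorem \ref{supply}, $N_{k+1}$ contains $N_k*L(\mathbb F_\infty)$.

Since $|j(A_1:B)|_2\le|j|_2$, Proposition \ref{outside} gives a unitary $U_1\in N_2$ such that $U_1A_1U_1^*$ is free from $B$ and $|U_1-1|_2\le9|j|_2$.

Suppose that $U_k\in N_{k+1}$ has been chosen with $U_kA_kU_k^*$ free from $B$. Take a semicircular $S\in N_{k+2}$ free from $N_{k+1}$. In the corner, $p_kSp_k$ is semicircular and free from $p_kN_{k+1}p_k$ \cite{frv}. So there is a Haar unitary $W_k\in p_kN_{k+2}p_k$ free from $p_kN_{k+1}p_k$. Put
\begin{equation*}
U_{k+1}=U_k(q_{t_k}+W_k)\in N_{k+2}.
\end{equation*}
Lemma \ref{corner}, applied to $A_{k+1}$ and $U_k^*BU_k$ in $N_{k+1}$, shows that $U_{k+1}A_{k+1}U_{k+1}^*$ is free from $B$.

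For $l\ge k$ we have $U_lq_{t_k}=U_kq_{t_k}$, so $|U_l-U_k|_2\le2(1-t_k)^{1/2}$. Hence $U_k$ converges in $L^2$ to a unitary $U$ with $|U-1|_2\le10|j|_2$. Also $UaU^*=U_kaU_k^*$ for $a\in A_k$. So $UA_kU^*$ is free from $B$ for every $k$, and therefore $UAU^*$ is free from $B$.
\end{proof}

\begin{cor}\label{knothe}
Let $X_1,\dots,X_n$ be bounded self-adjoint variables with conjugate variables $\xi_1,\dots,\xi_n\in L^2$. Then there are $(0,1)$-semicircular elements $S_k\in W^*(X_1,\dots,X_k)$ such that $S_k$ is free from $X_1,\dots,X_{k-1}$ and
\begin{equation*}
|S_k-X_k|_2\le\bigl(1+40\norm{X_k}^2\bigr)|\xi_k-X_k|_2 .
\end{equation*}
In particular $S_1,\dots,S_n$ are free.
\end{cor}

\begin{proof}
Each $X_k$ has finite free Fisher information, so its distribution has no atoms \cite{fisher}. Let $Y_k\in W^*(X_k)$ be the increasing function of $X_k$ which is $(0,1)$-semicircular. The conjugate variable of $X_k$ alone is $E_{W^*(X_k)}(\xi_k)$. So the one-variable free Talagrand inequality \cite{bv} and logarithmic Sobolev inequality \cite{fisher} give $|Y_k-X_k|_2\le|\xi_k-X_k|_2$. Put $S_1=Y_1$.

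For $k\ge2$, let $A=\C[X_k]$ and $B=\C\langle X_1,\dots,X_{k-1}\rangle$. On $A\vee B$ we have
\begin{equation*}
\delta_{A:B}\,x=\partial_{X_k:B}\,x\sh(X_k\otimes1-1\otimes X_k).
\end{equation*}
By Lemma \ref{parts}, $j(A:B)=E_{A\vee B}[\xi_k,X_k]$. Hence $|j(A:B)|_2\le2\norm{X_k}\,|\xi_k-X_k|_2$. Apply Theorem \ref{main} to $W^*(A)$ and $W^*(B)$, and put $S_k=UY_kU^*$. Then
\begin{equation*}
|S_k-X_k|_2\le|Y_k-X_k|_2+2\norm{X_k}\,|U-1|_2 ,
\end{equation*}
which gives the estimate.
\end{proof}

\begin{rmk}\label{final}
The inclusion $W^*(UAU^*\vee B)\subset W^*(A\vee B)$ cannot in general be made an equality. By \cite{mip} there is a self-adjoint tuple $Z$ whose algebra does not embed in $R^\omega$. Let $S$ be a semicircular tuple free from $Z$. Embeddable laws with a fixed norm bound form a closed set, so $X=Z+\epsilon S$ is not embeddable for small $\epsilon>0$. It has finite free Fisher information \cite{fisher}. Free products of abelian algebras are embeddable. So $W^*(X)$ is not generated by any free family of self-adjoint variables, and in at least one step of Corollary \ref{knothe} the inclusion is proper.

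Theorem \ref{supply} does show that, under the hypotheses of Theorem \ref{main}, $W^*(A\vee B)$ is generated by an increasing sequence of irreducible subfactors $N_k\supset B$ with $N_k*L(\mathbb F_\infty)\subset N_{k+1}$. We do not know whether $W^*(A\vee B)$ is always itself a free product of two diffuse algebras. We also do not know whether finite free mutual information is enough for the existence of $U$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{baizhou} Z. Bai and W. Zhou, \emph{Large sample covariance matrices without independence structures in columns}, Statist. Sinica 18 (2008), 425--442.

\bibitem{biane} P. Biane, \emph{Processes with free increments}, Math. Z. 227 (1998), 143--174.

\bibitem{bcg} P. Biane, M. Capitaine and A. Guionnet, \emph{Large deviation bounds for matrix Brownian motion}, Invent. Math. 152 (2003), 433--459.

\bibitem{bv} P. Biane and D. Voiculescu, \emph{A free probability analogue of the Wasserstein metric on the trace-state space}, Geom. Funct. Anal. 11 (2001), 1125--1138.

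\bibitem{curran} S. Curran, \emph{Analytic subordination results in free probability from non-coassociative derivation-comultiplications}, arXiv:0810.4733.

\bibitem{nongamma} Y. Dabrowski, \emph{A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption}, J. Funct. Anal. 258 (2010), 3662--3674.

\bibitem{pathspace} Y. Dabrowski, \emph{A non-commutative path space approach to stationary free stochastic differential equations}, arXiv:1006.4351.

\bibitem{spde} Y. Dabrowski, \emph{A free stochastic partial differential equation}, Ann. Inst. Henri Poincar\'e Probab. Stat. 50 (2014), 1404--1455.

\bibitem{convex} Y. Dabrowski, A. Guionnet and D. Shlyakhtenko, \emph{Free transport for convex potentials}, New Zealand J. Math. 52 (2021), 259--359.

\bibitem{dabioana} Y. Dabrowski and A. Ioana, \emph{Unbounded derivations, free dilations and indecomposability results for II$_1$ factors}, Trans. Amer. Math. Soc. 368 (2016), 4525--4560.

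\bibitem{transport} A. Guionnet and D. Shlyakhtenko, \emph{Free monotone transport}, Invent. Math. 197 (2014), 613--661.

\bibitem{jekel} D. Jekel, \emph{Conditional expectation, entropy, and transport for convex Gibbs laws in free probability}, Int. Math. Res. Not. (2022), 4514--4619.

\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, \emph{MIP$^*$=RE}, arXiv:2001.04383.

\bibitem{jko} R. Jordan, D. Kinderlehrer and F. Otto, \emph{The variational formulation of the Fokker--Planck equation}, SIAM J. Math. Anal. 29 (1998), 1--17.

\bibitem{nss} A. Nica, D. Shlyakhtenko and R. Speicher, \emph{Operator-valued distributions I. Characterizations of freeness}, Int. Math. Res. Not. (2002), 1509--1538.

\bibitem{openai} OpenAI, \emph{An isomorphism of the free group factors}, preprint, 2026.

\bibitem{ov} F. Otto and C. Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000), 361--400.

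\bibitem{popa} S. Popa, \emph{Free-independent sequences in type II$_1$ factors and related problems}, Ast\'erisque 232 (1995), 187--202.

\bibitem{shl} D. Shlyakhtenko, \emph{On the isomorphism of semicircular algebras}, arXiv:2610.19590.

\bibitem{stegall} C. Stegall, \emph{Optimization of functions on certain subsets of Banach spaces}, Math. Ann. 236 (1978), 171--176.

\bibitem{operations} D. Voiculescu, \emph{Operations on certain non-commutative operator-valued random variables}, Ast\'erisque 232 (1995), 243--275.

\bibitem{fisher} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory V. Noncommutative Hilbert transforms}, Invent. Math. 132 (1998), 189--227.

\bibitem{mutual} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory VI. Liberation and mutual free information}, Adv. Math. 146 (1999), 101--166.

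\bibitem{coalgebra} D. Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Int. Math. Res. Not. (2000), 79--106.

\bibitem{markovian} D. Voiculescu, \emph{Analytic subordination consequences of free Markovianity}, Indiana Univ. Math. J. 51 (2002), 1161--1166.

\bibitem{frv} D. Voiculescu, K. Dykema and A. Nica, \emph{Free random variables}, CRM Monograph Series 1, Amer. Math. Soc., 1992.

\bibitem{watanabe} S. Watanabe, \emph{On discontinuous additive functionals and L\'evy measures of a Markov process}, Japan. J. Math. 34 (1964), 53--70.

\end{thebibliography}

\end{document}
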